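\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{exmp}[thm]{Example}
\newenvironment{pf}{\par\noindent{\bf Proof.}\enspace\ignorespaces}{\hfill$\Box$\par\medskip}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title[Five squares and descent on Shimura curves]{Five squares in arithmetic progression and descent on Shimura curves}
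\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gonz\'alez-Jim\'enez and Xarles showed that a quadratic field $\bQ(\sqrt D)$ contains five squares in non-constant arithmetic progression exactly when a certain genus five curve $C_D$ has a rational point, and they gave several necessary conditions for this. We show that $C_D$ is a twist of a Shimura curve of discriminant $6$. We then prove that finite descent is the only obstruction to the existence of rational points on twisted Shimura curves over $\bQ$ without elliptic points. This gives a necessary and sufficient condition: $\bQ(\sqrt D)$ contains such a progression if and only if every unramified Galois covering of $C_D$ has an everywhere locally soluble twist. We also bound the logarithmic height of the rational points of $C_D$ by $O(D\log^2D)$, and deduce that only $O(\sqrt X\log X)$ values $D\le X$ occur.
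\end{abstract}

\maketitle

\section{Introduction}

It goes back to Fermat and Euler that a non-constant arithmetic progression of rational squares has at most three terms. Over quadratic fields the maximum is five, by a theorem of Xarles \cite{Xa}. Gonz\'alez-Jim\'enez and Xarles \cite{GX} asked which quadratic fields attain it. For a square-free integer $D\ne1$, they proved that $\bQ(\sqrt D)$ does so if and only if the genus $5$ curve
$$
C_D:\quad X_0^2-2X_1^2+X_2^2=X_1^2-2X_2^2+DX_3^2=X_2^2-2DX_3^2+X_4^2=0
$$
has a rational point. They gave local conditions, rank conditions and a Mordell--Weil sieve, which together leave only $D=409$ and $D=4688329$ below $10^{13}$. These tests are only known to be necessary. The aim of this paper is to give a local test that is also sufficient.

The natural candidate is descent. A rational point of a curve lifts to some twist of any unramified Galois covering. So a covering with no everywhere locally soluble twist proves that there are no rational points. Stoll \cite{St} conjectured that such a covering exists for every curve of genus at least $2$ without rational points. This is known when the curve maps non-trivially to an abelian variety of rank $0$ with finite Tate--Shafarevich group. But $C_{2521}$, for example, has no rational points although its five elliptic quotients have positive rank \cite[\S5]{GX}.

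We will prove that \emph{whenever $C_D(\bQ)$ is empty, some covering of $C_D$ has no everywhere locally soluble twist} (Corollary \ref{five}). No hypothesis on ranks or Tate--Shafarevich groups is needed. The reason is that $C_D$ is a twist of a Shimura curve attached to the quaternion algebra of discriminant $6$ (Proposition \ref{shimura}), a fact that we have not found in the literature. Our main result, Theorem \ref{main}, gives the same conclusion for \emph{every twisted Shimura curve over $\bQ$ without elliptic points}, of any discriminant and level.

The idea of turning an unobstructed adelic point into a Galois representation, and then applying modularity, is due to Helm and Voloch \cite{HV}, who treated integral points on twists of modular curves. It was used by Stix \cite{Sx} for birational sections, and by Baldi and Grossi \cite{BGr} for Hilbert modular varieties. Patrikis, Voloch and Zarhin \cite{PVZ} applied it to moduli of abelian varieties, assuming the Hodge, Tate and Fontaine--Mazur conjectures. In our case the abelian surfaces with their quaternionic multiplication are never defined over $\bQ$, so only a projective representation is available. We have to recover the quaternion algebra from it, and then descend a point from a larger field. Representations of CM type need a separate argument.

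The same description of $C_D$ bounds its rational points. We will show that their logarithmic height is $O(D\log^2D)$, with an effective constant (Theorem \ref{height}). Hence only $O(\sqrt X\log X)$ values $D\le X$ occur (Corollary \ref{count}); density zero was conjectured in \cite[\S8]{GX}. Bounding heights through modularity is the method of Frey, Murty--Pasten \cite{MP} and von K\"anel \cite{vK}, and Alp\"oge \cite{Al} applied it to compact curves, including examples from an arithmetic triangle group. The $abc$ inequality would give the much stronger bound $O(\log D)$ (see \cite{Gr}). The recent preprint \cite{Bq} quotes an $abc$ inequality from work of Alp\"oge, Anonymous and Claude, which we have not seen and do not use. Such a result would supersede Theorem \ref{height} and Corollary \ref{count}. Theorem \ref{main} concerns adelic points, and we know no way to deduce it from a height inequality.

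The paper is organized as follows. Section \ref{sec_tw} defines twisted Shimura curves, and section \ref{sec_five} shows that $C_D$ is one. In section \ref{sec_mod} we study the Galois representations that come from a point of the Shimura tower at every place, and in section \ref{sec_desc} we deduce the main theorem. Section \ref{sec_height} contains the height bound. In the last section we count the fields and list some questions that remain open.

\section{Twisted Shimura curves}\label{sec_tw}

Let $B$ be an indefinite quaternion division algebra over $\bQ$, with conjugation $b\mapsto\bar b$, reduced norm $\nr$ and reduced trace $\tr$. Let $\cO$ be a maximal order. We write $\bA_f$ for the finite adeles, $\hat B=B\otimes\bA_f$ and $\hat\cO=\cO\otimes\hat\bZ$. The group
$$
\cG=\hat B^*/\bA_f^*
$$
is the restricted product of the groups $\cG_\ell=B_\ell^*/\bQ_\ell^*$. If $\rho$ is a homomorphism to $\cG$, we denote its components by $\rho_\ell$. The absolute Galois group of a field $k$ is denoted by $G_k$.

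Let $Y$ be the tower of Shimura curves over $\bQ$ attached to $B^*/\bQ^*$. A point of $Y$ over an algebraically closed field of characteristic $0$ is a pair $y=(A,\eta)$. Here $A$ is an abelian surface with an embedding $B\to\End^0(A)$, and $\eta$ is a generator of the rational adelic Tate module $\hat V(A)$ over $\hat B$. Pairs are taken up to $B$-linear quasi-isogeny and up to multiplication of $\eta$ by $\bA_f^*$. The group $\cG$ acts on the right by $(A,\eta)g=(A,\bar g\eta)$, and this action commutes with the Galois action. We always choose $A$ in its isogeny class so that its integral Tate module is $\hat\cO\eta$. Then $\cO$ acts on $A$.

We will use the following standard facts (see \cite{Bu} and \cite[Chapter 43]{Vo}).

\begin{itemize}
\item[(S1)] If $K\subset\cG$ is compact and open, then $Y/K$ is a smooth projective curve over $\bQ$. Its geometric components are indexed by $\bA_f^*/\bQ_{>0}\nr(\tilde K)$, where $\tilde K$ is the preimage of $K$ in $\hat B^*$.
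\item[(S2)] Either $\End^0(A)=B$ and $y$ has trivial stabilizer in $\cG$, or $\End_\cO(A)$ is an imaginary quadratic order $R$. In the second case we say that $y$ has CM by $R$. The points with CM by a given $R$ have finite image in $Y/K$. The stabilizer in $K$ of any point is finite.
\item[(S3)] The surface $A$ has potentially good reduction. At a prime $p$ where $B$ splits, the geometric special fibre $A_0$ is supersingular or ordinary. If it is ordinary, then $\End_\cO(A_0)$ is an imaginary quadratic order whose completion at $p$ is $\bZ_p\times\bZ_p$.
\end{itemize}

We identify $\hat B$ with $\hat V(A)$ by $b\mapsto\bar b\eta$. Then the maps that commute with the action of $B$ become left multiplications. In particular, if $A$ and its $B$-action are defined over a field $F$, then $G_F$ acts through a homomorphism
$$
r_y:G_F\longrightarrow\hat B^*,
$$
whose reduced norm is the cyclotomic character. If $B$ splits at $\ell$, then $V_\ell(A)\cong r_{y,\ell}\oplus r_{y,\ell}$.

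Let $\rho:G_k\to\cG$ be a continuous homomorphism. We say that a point $y\in Y(\bar k)$ \emph{realizes} $\rho$ if
$$
\sigma(y)=y\,\rho(\sigma)\quad\mbox{for all }\sigma\in G_k.
$$

\begin{lem}\label{unique}
Suppose that $y=(A,\eta)$ realizes $\rho:G_k\to\cG$.
\begin{itemize}
\item[(i)] On some open subgroup of $G_k$, the homomorphism $\rho$ is the class of $r_y$ modulo $\bA_f^*$.
\item[(ii)] Suppose that $k$ is a number field and that $y$ has no CM. Then every open subgroup of $G_k$ has Zariski dense image under every $\rho_\ell$. Moreover, $y$ is the only point of $Y(\Qb)$ that realizes the restriction of $\rho$ to an open subgroup.
\end{itemize}
\end{lem}

\begin{pf}
For $\sigma$ in a small open subgroup we have $y\,r_y(\sigma)=\sigma(y)=y\rho(\sigma)$. So the class of $r_y(\sigma)\rho(\sigma)^{-1}$ lies in the stabilizer of $y$ in a compact open subgroup. This stabilizer is finite, and (i) follows by continuity.

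In case (ii) we have $\End^0(A)=B$. By Faltings' theorem \cite{Fa}, the two-dimensional representation $r_{y,\ell}\otimes\Qb_\ell$ is irreducible on every open subgroup. This gives the density.

Let $y'=(A',\eta')$ be another point that realizes $\rho$ on an open subgroup. Near the identity, $r_{y,\ell}$ and $r_{y',\ell}$ have the same projectivization and the same norm, so they agree on a smaller open subgroup. By Faltings' theorem $A$ and $A'$ are isogenous, and by the Skolem--Noether theorem the isogeny can be taken $B$-linear. Hence $y'=yg$ for some $g\in\cG$. Since $y$ has trivial stabilizer, $g$ commutes with the image under $\rho$ of an open subgroup. By density, $g=1$.
\end{pf}

A point of $Y/K$ is \emph{elliptic of order $e$} if the points of $Y$ above it have stabilizer of order $e>1$ in $K$. Now let $K\subset K'$ be compact open subgroups of $\cG$, with $K$ normal in $K'$. Suppose that $Y/K$ is geometrically connected and has no elliptic points, so that its genus is at least $2$. Given a continuous homomorphism $\xi:G_\bQ\to K'/K$, let $Z$ be the twist of $Y/K$ on which $\sigma$ acts by $z\mapsto\sigma(z)\xi(\sigma)^{-1}$. We call $Z$ a \emph{twisted Shimura curve}. Examples are the Shimura curves of Eichler level without elliptic points, and their quadratic twists by Atkin--Lehner involutions.

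Since $K$ acts freely on $Y$, a point $y\in Y(\Qb)$ lies above a rational point of $Z$ if and only if it realizes a homomorphism $G_\bQ\to K'$ lifting $\xi$.

\section{The $5$ squares curve is a Shimura curve}\label{sec_five}

For non-zero integers ${\bf b}=(b_0,\dots,b_4)$, let $C_{\bf b}\subset\bP^4$ be the curve defined by the condition that the numbers $a_i=b_iX_i^2$ are in arithmetic progression. Thus $C_D=C_{(1,1,1,D,1)}$. We write $d$ for the common difference and $x=a_2/d$. The progression is proportional to $x-2,\dots,x+2$. So, over $\Qb$, the map $x:C_{\bf b}\to\bP^1$ is the maximal abelian covering of exponent $2$ unramified outside $\{0,\pm1,\pm2\}$. It has degree $16$.

In this section $B$ has discriminant $6$. Put
$$
G=\cG_2\times\cG_3\times\prod_{\ell\ge5}\PGL_2(\bZ_\ell),\qquad X^*=Y/G.
$$
The curve $X^*$ is the quotient of the Shimura curve of $\cO$ by its Atkin--Lehner group. It has genus $0$, and it is uniformized by the triangle group $(2,4,6)$; see \cite{El}. Its three elliptic points have different orders, so they are rational. We choose the coordinate $t$ on $X^*\cong\bP^1_\bQ$ that takes the values $0,1,\infty$ at the points of order $4,2,6$ respectively.

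\begin{prop}\label{shimura}
The curve $C_{\bf b}$ is a twisted Shimura curve with $K\subset K'\subset G$. Its natural map to $X^*$ is given by
\begin{equation}\label{belyi}
t=\frac{27x^2}{4(x^2-1)^3},\qquad 1-t=\frac{(x^2-4)(2x^2+1)^2}{4(x^2-1)^3}.
\end{equation}
\end{prop}

The level is supported at $2$. Write $\cO_2=\bZ_2[\omega]\oplus\bZ_2[\omega]j$, where $\omega^2+\omega+1=0$, $j^2=2$ and $j\omega=\bar\omega j$. Then $\cO_2/2\cO_2=\bF_4\oplus\bF_4j$. Consider the following subgroups of $\cG_2$:
$$
\Delta=\langle j,\ 1+j\cO_2\rangle,\quad
H=\langle j,\ 1+j,\ 1+2\cO_2\rangle,\quad
\Phi=\langle 1+2j,\ 1+4\cO_2\rangle.
$$

\begin{lem}\label{groups}
We have $[\cG_2:\Delta]=3$ and $[\Delta:H]=2$. The group $\Phi$ is normal in $\Delta$, and $H/\Phi\cong(\bZ/2\bZ)^4$.
\end{lem}

\begin{pf}
The elements $1,\omega,\omega^2$ represent the cosets of $\Delta$. A unit congruent to $1+vj$ modulo $2$ lies in $H$ if and only if $v\in\bF_2$. Since $\bZ_2^*$ is trivial in $\cG_2$, a unit $1+2z$ lies in $\Phi$ if and only if $z\in\bF_2\oplus\bF_2j$ modulo $2$. Hence $[\Delta:H]=2$ and $[H:\Phi]=2\cdot2\cdot4$. Conjugation by $\Delta$ fixes $j$ modulo $2$, so $\Phi$ is normal in $\Delta$.

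The squares $j^2=2$, $(1+j)^2=1+2(1+j)$ and $(1+2z)^2$ lie in $\Phi$. The elements $j$ and $1+j$ commute. The commutator of $g$ and $1+2z$ is congruent to $1+2(gzg^{-1}-z)$ modulo $4$. For $z=u+vj$ we have, modulo $2$,
$$
jzj^{-1}-z\equiv(\bar u-u)+(\bar v-v)j,\qquad (1+j)z(1+j)^{-1}-z\equiv(\bar u-u)j.
$$
Both lie in $\bF_2\oplus\bF_2j$. So $H/\Phi$ is abelian of exponent $2$.
\end{pf}

\noindent{\bf Proof of Proposition \ref{shimura}.}
We regard $\Delta$, $H$ and $\Phi$ as subgroups of $G$, by taking the full factor of $G$ at every odd prime. The norms from $\Phi$ then contain $(1+4\bZ_2)\times\bQ_3^*\times\prod_{\ell\ge5}\bZ_\ell^*$. Since $3\equiv-1\pmod4$, the curve $Y/\Phi$ is geometrically connected by (S1). We will identify each step of the tower
$$
Y/\Phi\longrightarrow Y/H\longrightarrow Y/\Delta\longrightarrow X^*.
$$

The triangle group is generated by elements $\alpha$ and $\beta$ of orders $4$ and $6$, with $\alpha\beta$ of order $2$. Up to scalars, $\alpha=1+i$ with $i^2=-1$, and $\beta$ has trace $3$ and norm $3$. The group $\cG_2$ acts on $\cG_2/\Delta$ through $\bF_4^*\rtimes\langle j\rangle\cong S_3$. The element $\alpha$ has odd valuation, so it acts as a transposition. The element $\beta$ is a unit of odd trace, so it acts as a $3$-cycle. Hence $Y/\Delta\to X^*$ has ramification types $(2,1)$, $(2,1)$ and $(3)$ over $t=0,1,\infty$.

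There is only one such covering over $\Qb$, and it has no non-trivial automorphisms. So over $\bQ$ it is
$$
t=\frac{27u}{4(u-1)^3},\qquad 1-t=\frac{(u-4)(2u+1)^2}{4(u-1)^3}.
$$
The elliptic points of $Y/\Delta$ are $u=0$, of order $4$, and $u=1,4,\infty$, of order $2$.

The double covering $Y/H\to Y/\Delta$ is branched at two or four of these points. By Lemma \ref{groups}, the curve $Y/H$ has a connected abelian covering of exponent $2$ and degree $16$, unramified outside its elliptic points. If there were four branch points, $Y/H$ would have genus $1$ and one elliptic point, which allows degree at most $4$. If there were two, both different from $u=0$, it would have genus $0$ and four elliptic points, which allows degree at most $8$. So the branch points are $u=0$ and exactly one other.

We claim that the other one is $u=\infty$. Since $\nr(i-1)=2$, we have $i\equiv1+vj$ modulo $2$ with $v\ne0$. The three conjugates $\omega^{-k}i\omega^k$ are congruent to $1+v\omega^kj$, so exactly one of them lies in $H$. The point $u=0$ corresponds to the $k$ with $\omega^{-k}\alpha\omega^k\in\Delta$. For this $k$, the class of $\omega^{-k}i\omega^k$ is a square in $\Delta$, so it lies in $H$. The other two conjugates generate inertia groups at $u=\infty$, and they do not lie in $H$. This proves the claim.

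Therefore, over $\Qb$, the curve $Y/H$ is the $x$-line with $u=x^2$. Its elliptic points are $x=0,\pm1,\pm2$, all of order $2$. Comparing degrees, $Y/\Phi$ is the maximal abelian covering of exponent $2$ unramified outside them. So $Y/\Phi$ has no elliptic points, and over $\Qb$ it is isomorphic to $C_{\bf b}$ as a covering of the $u$-line. The automorphism group of $Y/\Phi\to Y/\Delta$ is the constant group $\Delta/\Phi$. Hence $C_{\bf b}$ is the twist of $Y/\Phi$ by a homomorphism $G_\bQ\to\Delta/\Phi$.\hfill$\Box$
\medskip

In homogeneous form, (\ref{belyi}) is the identity
\begin{equation}\label{identity}
a_0a_4(2a_2^2+d^2)^2+27a_2^2d^4=4(a_1a_3)^3,
\end{equation}
which holds for every five-term arithmetic progression.

\begin{exmp}
The progression $7^2,13^2,17^2,409,23^2$ has $d=120$, and (\ref{identity}) reads
$$
(161\cdot181442)^2+27\cdot2040^4=4\cdot409^3\cdot13^6.
$$
\end{exmp}

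\section{The modularity condition}\label{sec_mod}

The algebra $B$ is again arbitrary. Throughout this section $\rho:G_\bQ\to\cG$ is a continuous homomorphism with the following property: for every place $v$, the restriction of $\rho$ to $G_{\bQ_v}$ is realized by a point $y_v=(A_v,\eta_v)\in Y(\Qb_v)$. Our aim is to realize $\rho$ itself.

For an invertible element $g$ of a quaternion algebra, put $\kappa(g)=\tr(g)^2/\nr(g)$. This depends only on $g$ modulo scalars. For a newform $f$ and an embedding $\lambda$ of its coefficient field in $\Qb_\ell$, let $\rho_{f,\lambda}$ be the associated Galois representation.

We will use the following case of the Fontaine--Mazur conjecture. Its proof was completed by Pan \cite[Theorem 1.0.4]{Pan}, after work of Skinner--Wiles, Kisin, Emerton, Khare--Wintenberger and others. Let $\ell\ge5$, and let $r:G_\bQ\to\GL_2(\Qb_\ell)$ be continuous, irreducible, odd, unramified at almost all primes, and potentially semistable at $\ell$ with distinct Hodge--Tate weights. Then $r$ comes from a cuspidal eigenform, up to a twist.

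\begin{prop}\label{modular}
There is a newform $f$ of weight $2$ such that $\kappa\circ\rho_\ell=\kappa\circ\rho_{f,\lambda}$ for all $\ell$ and all $\lambda$. If $\varepsilon$ is its character, then $a_p(f)^2/\varepsilon(p)\in\bQ$ for almost all $p$.
\end{prop}

\begin{pf}
By Lemma \ref{unique}(i) and (S3), the image under $\rho_\ell$ of the inertia group at any $p\ne\ell$ is finite. The compact $\ell$-adic Lie group $\rho_\ell(G_\bQ)$ has a torsion-free open normal subgroup. Hence each $\rho_\ell$ is unramified at almost all primes.

Fix a prime $\ell_0\ge5$ at which $B$ splits. By Tate's lifting theorem (see \cite{Pat}), $\rho_{\ell_0}$ lifts to a continuous representation $r:G_\bQ\to\GL_2(\Qb_{\ell_0})$, unramified at almost all primes. Every $\ell_0$-adic character of $G_\bQ$ is the product of a square and a character of finite order. So we may assume that $\det r$ is the cyclotomic character times a character of finite order.

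For each prime $p$, on an open subgroup of $G_{\bQ_p}$, the representation $r$ is a twist of $r_{y_p,\ell_0}$. Comparing determinants, the twisting character has finite order. For $p=\ell_0$, this shows that $r$ is potentially crystalline with Hodge--Tate weights $0$ and $1$. For the unramified $p\ne\ell_0$, it shows that the Frobenius eigenvalues of $r$ are algebraic numbers of absolute value $\sqrt p$.

If $r$ were reducible, its constituent of Hodge--Tate weight $0$ would have finite order. This contradicts the size of the eigenvalues, so $r$ is irreducible.

Let $c$ be complex conjugation. The relation $c(y_\infty)=y_\infty\rho(c)$ gives an antiholomorphic $B$-linear quasi-isogeny of $A_\infty(\bC)$ to itself, which acts on $V_{\ell_0}(A_\infty)$ by a representative of $\rho_{\ell_0}(c)$. It anticommutes with the complex structure, so it is not a scalar. Hence $r$ is odd. By the theorem quoted above, $r\cong\rho_{f,\lambda_0}$ for a newform $f$ of weight $2$.

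It remains to compare the other components. Let $\sigma\in G_{\bQ_p}$ lift Frobenius, and let $A_{p,0}$ be the geometric special fibre of $A_p$. The relation $\sigma(y_p)=y_p\rho(\sigma)$ gives a $B$-linear quasi-isogeny $\sigma(A_p)\to A_p$. Composing its reduction with the Frobenius isogeny, we obtain an element
\begin{equation}\label{frob}
\pi_p\in\End^0_B(A_{p,0})
\end{equation}
that acts on $V_\ell(A_p)$ by a representative of $\rho_\ell(\sigma)$, for every $\ell\ne p$. The characteristic polynomial of $\pi_p$ on $V_\ell(A_p)$ has rational coefficients and does not depend on $\ell$. So $\kappa(\rho_\ell(\sigma))$ is a rational number independent of $\ell\ne p$. Taking $\ell=\ell_0$, we see that it equals $a_p(f)^2/(p\,\varepsilon(p))$ for almost all $p$. Chebotarev's theorem concludes the proof.
\end{pf}

The function $\kappa$ determines both the representation and the quaternion algebra, in the following sense.

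\begin{lem}\label{adjoint}
Let $Q_1$ and $Q_2$ be quaternion algebras over a field $k$ of characteristic $0$, and let $\psi_i:\Gamma\to Q_i^*/k^*$ be group homomorphisms with $\kappa\circ\psi_1=\kappa\circ\psi_2$. If $\psi_1$ has Zariski dense image, then some isomorphism of $k$-algebras $Q_1\to Q_2$ carries $\psi_1$ to $\psi_2$.
\end{lem}

\begin{pf}
Let $V_i\subset Q_i$ be the space of elements of trace zero. The group $\Gamma$ acts on it by conjugation, with character $\kappa\circ\psi_i-1$. Since $V_1$ is absolutely irreducible, there is a $\Gamma$-isomorphism $V_1\to V_2$. The bracket is a $\Gamma$-isomorphism $\bigwedge^2V_i\to V_i$, and by Schur's lemma such an isomorphism is unique up to a scalar. So we can rescale $V_1\to V_2$ to make it an isomorphism of Lie algebras. It extends to an isomorphism of algebras, because $2vw=[v,w]+\tr(vw)$ on $V_i$, and $4\tr(vw)$ is the Killing form.
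\end{pf}

We now separate two cases, according to whether $f$ has complex multiplication.

\begin{prop}\label{noCM}
If $f$ has no CM, then $\rho$ is realized by a point of $Y(\Qb)$.
\end{prop}

\begin{pf}
Let $A_f$ be the abelian variety attached to $f$. By theorems of Ribet (see \cite[\S5]{Ri} and \cite{Py}), it is isogenous over $\Qb$ to a power of a simple abelian variety. The centre of the endomorphism algebra of this simple factor is generated by the numbers $a_p(f)^2/\varepsilon(p)$, for $p$ outside any finite set. When this centre is $\bQ$, as it is here, the factor is an elliptic curve without CM or a surface with quaternionic multiplication.

Let $A$ be this surface, or the square of this elliptic curve. Then $B'=\End^0(A)$ is a quaternion algebra over $\bQ$. Choose a Galois number field $F$ over which $A$, its endomorphisms and the decomposition of $A_f$ are defined. As in section \ref{sec_tw}, a generator $\eta$ of $\hat V(A)$ gives a homomorphism $r:G_F\to(B'\otimes\bA_f)^*$. By Faltings' theorem, each $r_\ell$ has Zariski dense projective image. Over $\Qb_\ell$ it is isomorphic to the restriction of $\rho_{f,\lambda}$ to $G_F$.

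Hence $\kappa\circ r_\ell=\kappa\circ\rho_\ell$ on $G_F$. Lemma \ref{adjoint} gives $B'_\ell\cong B_\ell$ for every $\ell$, so we may identify $B'$ with $B$. By the same lemma and the Skolem--Noether theorem, there are elements $g_\ell\in\cG_\ell$ such that
$$
\rho_\ell(\sigma)=g_\ell^{-1}\,r_\ell(\sigma)\,g_\ell\quad\mbox{in $\cG_\ell$, for all }\sigma\in G_F.
$$

For almost all $\ell$, the images of $\rho_\ell$ and $r_\ell$ in $\cG_\ell$ lie in $\PGL_2(\bZ_\ell)$, and $r_\ell$ is irreducible modulo $\ell$ (again by \cite{Fa}). Then $r_\ell(G_F)$ fixes only one vertex of the tree of $\PGL_2(\bQ_\ell)$, which forces $g_\ell\in\PGL_2(\bZ_\ell)$. So $g=(g_\ell)$ belongs to $\cG$, and the point $y=(A,\eta)g$ realizes the restriction of $\rho$ to $G_F$.

Finally, let $\tau\in G_\bQ$ and put $y'=\tau(y)\rho(\tau)^{-1}$. For $\sigma\in G_F$ we have
$$
\sigma(y')=\tau(y)\,\rho(\tau^{-1}\sigma\tau)\rho(\tau)^{-1}=y'\rho(\sigma).
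$$
By Lemma \ref{unique}(ii), $y'=y$. So $y$ realizes $\rho$.
\end{pf}

In the CM case this uniqueness fails. Instead, we can locate half of the local points.

\begin{prop}\label{CM}
Suppose that $f$ has CM by the imaginary quadratic field $M$. Then there is an order $R$ such that $y_p$ has CM by $R$ for almost all primes $p$ that split in $M$.
\end{prop}

\begin{pf}
By Proposition \ref{modular}, the adjoint representation of $\rho_\ell$ has two constituents over $\Qb_\ell$. One is the quadratic character of $M$. The other is irreducible of dimension $2$ and has infinite image. So the Zariski closure of $\rho_\ell(G_\bQ)$ is the normalizer of a maximal torus, and $G_M$ maps into the torus. That is, $\rho_\ell(G_M)\subset E_\ell^*/\bQ_\ell^*$ for a quadratic \'etale subalgebra $E_\ell\subset B_\ell$. Put $R_\ell=E_\ell\cap\cO_\ell$.

Let $p$ be a large prime that splits in $M$. The quotient of the two Frobenius eigenvalues of $f$ at $p$ is not a root of unity. By Lemma \ref{unique}(i), the same holds for the Frobenius of the reduction of $A_p$. So $A_{p,0}$ is ordinary, and $R^{(p)}=\End_\cO(A_{p,0})$ is an order in the field $\bQ(\pi_p)$, with $\pi_p$ as in (\ref{frob}). For $\ell\ne p$, the element $\pi_p$ acts on $V_\ell(A_p)$ by a generator of $E_\ell$. Hence
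$$
R^{(p)}\otimes\bZ_\ell\cong R_\ell\quad\mbox{for }\ell\ne p,\qquad R^{(p)}\otimes\bZ_p\cong\bZ_p\times\bZ_p.
$$
It follows that the field $\bQ(\pi_p)$ does not depend on $p$, and that $R_\ell$ is maximal for almost all $\ell$. So, after discarding finitely many $p$, all the orders $R^{(p)}$ are equal to one order $R$, and $R_p\cong\bZ_p\times\bZ_p$.

Enlarge the field of definition of $A_p$ so that it has good reduction and Lemma \ref{unique}(i) applies. Then its Galois group acts on $T_p(A_p)=\cO_p$ through $E_p^*$. The two non-trivial idempotents of $R_p$ commute with this action and with the action of $\cO$. By Tate's theorem on homomorphisms of $p$-divisible groups, they split $A_p[p^\infty]$ over the ring of integers into two factors of height $2$.

Each factor has an action of $\cO_p\cong M_2(\bZ_p)$. So it is the square of a group of height $1$, and it is \'etale or multiplicative. Therefore the connected-\'etale sequence of $A_p[p^\infty]$ splits, and $A_p$ is the Serre--Tate canonical lift of its reduction. All the endomorphisms of the reduction lift, so $\End_\cO(A_p)=R$.
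\end{pf}

\section{The descent obstruction}\label{sec_desc}

Let $Z$ be a smooth, projective and geometrically connected curve over a number field $k$. In this section, a \emph{covering} of $Z$ is a torsor over $Z$ under a finite group scheme over $k$. An adelic point $(P_v)$ \emph{survives} a covering if it lifts to an adelic point of some twist of it. We need two known results.

\begin{itemize}
\item[(D1)] (Harari--Stix \cite{HS}.) The point $(P_v)$ survives all coverings if and only if $\pi_1(Z)\to G_k$ has a section whose restriction to each $G_{k_v}$ is conjugate, under the geometric fundamental group, to the section defined by $P_v$.
\item[(D2)] (Stoll \cite[Theorem 8.2]{St}.) Suppose that $Z$ has positive genus and that $Z_0\subset Z$ is a finite subscheme. If $(P_v)$ survives all abelian coverings, and $P_v\in Z_0(k_v)$ for a set of places of density one, then there is a point of $Z_0(k)$ equal to $P_v$ at every finite place.
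\end{itemize}

\begin{thm}\label{main}
Let $Z$ be a twisted Shimura curve over $\bQ$, as defined in section \ref{sec_tw}. Then $Z(\bQ)\ne\emptyset$ if and only if every covering of $Z$ has a twist that is everywhere locally soluble.
\end{thm}

\begin{pf}
A rational point lifts to a twist of any covering, which gives one implication.

Conversely, suppose that every covering has an everywhere locally soluble twist. Since $Z$ is projective, each covering has only finitely many such twists. So the adelic points that survive it form a non-empty compact set. A point that survives the fibre product of two coverings survives both. By compactness, some adelic point $(P_v)$ survives all coverings. Let $s$ be the section given by (D1).

Let $K$, $K'$ and $\xi$ be the data that define $Z$. The group
$$
\mathcal N=\{(g,\sigma)\in K'\times G_\bQ\ :\ gK=\xi(\sigma)\}
$$
acts on $Y_{\Qb}$ by $y\mapsto\sigma(y)g^{-1}$. Since $K$ acts freely, $Y_{\Qb}\to Z$ is a pro-\'etale torsor under $\mathcal N$. It gives a homomorphism $\pi_1(Z)\to\mathcal N$ compatible with the projections to $G_\bQ$. Its composition with $s$ has the form $\sigma\mapsto(\rho(\sigma),\sigma)$, where $\rho:G_\bQ\to K'$ is a continuous homomorphism lifting $\xi$.

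The local condition in (D1) says that $s(G_{\bQ_v})$ fixes some point $y_v\in Y(\Qb_v)$ above $P_v$. In other words, $y_v$ realizes the restriction of $\rho$ to $G_{\bQ_v}$. So the results of section \ref{sec_mod} apply. Let $f$ be the newform of Proposition \ref{modular}.

If $f$ has no CM, then Proposition \ref{noCM} gives a point of $Y(\Qb)$ that realizes $\rho$. Its image in $Z$ is rational.

Suppose that $f$ has CM by $M$, and let $R$ be the order of Proposition \ref{CM}. By (S2), the points with CM by $R$ define a finite subscheme $Z_0\subset Z$. We have $P_p\in Z_0(\bQ_p)$ for almost all $p$ that split in $M$. Now regard $(P_v)$ as an adelic point over $M$. It survives all coverings of $Z_M$, by (D1) applied to the restriction of $s$. The split primes have density one in $M$. So (D2) gives a point $P\in Z_0(M)$ equal to $P_p$ at every place above every prime $p$. Using the two places above a split prime, we see that $P$ equals its conjugate. Hence $P\in Z(\bQ)$.
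\end{pf}

Combining this theorem with Proposition \ref{shimura} and \cite[\S3]{GX}, we obtain the criterion announced in the introduction.

\begin{cor}\label{five}
The curve $C_{\bf b}$ has a rational point if and only if each of its coverings has an everywhere locally soluble twist. In particular, for a square-free integer $D\ne1$, the field $\bQ(\sqrt D)$ contains five squares in non-constant arithmetic progression if and only if every covering of $C_D$ has an everywhere locally soluble twist.
\end{cor}

\section{Bounding the points of $C_D$}\label{sec_height}

In this section $B$ has discriminant $6$, and all the implied constants are absolute and effectively computable. We denote by $h$ the logarithmic Weil height and by $h_F$ the stable Faltings height.

\begin{thm}\label{height}
Let $m$ be the product of the primes dividing $b_0\cdots b_4$. Every point $P\in C_{\bf b}(\bQ)$ satisfies $h(x(P))\ll m^2\log^2(2m)$. If $D$ is square-free, every point $P\in C_D(\bQ)$ satisfies
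$$
h(x(P))\ll D\log^2(2D).
$$
\end{thm}

Let $t\in X^*(\bQ)$ be the image of $P$. The rational CM points of $X^*$, which include $0,1,\infty$, come from orders of class number at most $4$. They form a known finite list (see \cite{El}). So we may assume that $t$ is not a CM point.

Choose $y=(A,\eta)$ above $P$. It realizes a homomorphism $\rho:G_\bQ\to G$, and we let $f$ be the newform of Proposition \ref{modular}. By Lemmas \ref{unique} and \ref{adjoint}, the projectivization of $\rho_{f,\lambda}$ is isomorphic to $\rho_\ell$ over $\Qb_\ell$. This remains true if we twist $f$ by a Dirichlet character. We will bound first the level of $f$, and then the height of $A_f$.

\begin{lem}\label{level}
Some twist of $f$ has level $N\ll m^2$. If $P\in C_D(\bQ)$, some twist has level $N\ll D$.
\end{lem}

\begin{pf}
A Dirichlet character can be prescribed on the inertia groups at finitely many primes, so we may work at one prime $p$ at a time. By Carayol's theorem \cite{Ca}, the exponent of $p$ in $N$ is the conductor exponent of the restriction $W$ of $\rho_{f,\lambda}$ to the Weil group at $p$, for any $\ell\ne p$.

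By (S3), $W$ is semisimple and inertia has finite image. So either $W=\chi_1\oplus\chi_2$, or $W$ is irreducible and its projective image is finite and not cyclic. In the first case we twist so that $\chi_2$ is unramified. Recall also that, for odd $\ell$, a finite subgroup of $\PGL_2(\bZ_\ell)$ injects into $\PGL_2(\bF_\ell)$.

For $p\le5$ we take $\ell=7$. In the first case, $\chi_1$ has bounded order on inertia. In the second case there are only finitely many possible projective representations, and each one determines $W$ up to a twist. In both cases the conductor is bounded after twisting.

For $p\ge7$ we take $\ell=5$. The kernel of $G\to\PGL_2(\bF_5)\cong S_5$ defines an $S_5$-covering of $X^*$, with ramification indices $4,2,6$ over $0,1,\infty$. It is geometrically connected by (S1), because $2$ is not a square modulo $5$. The reduction $\bar\rho_5$ of $\rho_5$ is its specialization at $t$. Since $p\nmid120$ and $S_5$ has trivial centre, the covering extends to an \'etale covering of $\bP^1_{\bZ_p}\setminus\{0,1,\infty\}$, tamely ramified along the three sections (Grothendieck, Beckmann \cite{Be}).

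So $\bar\rho_5$ is unramified at $p$ if $t$ and $1-t$ are $p$-adic units. Otherwise, let $(w,e)$ be the one of the pairs $(t,4)$, $(1-t,2)$, $(1/t,6)$ with $v_p(w)>0$. By Abhyankar's lemma, there are $\gamma,\varphi\in S_5$, with $\gamma$ of order $e$ and $\varphi\gamma\varphi^{-1}=\gamma^p$, such that $\bar\rho_5(G_{\bQ_p})\subset\langle\gamma,\varphi\rangle$ and the image of inertia is generated by $\gamma^{v_p(w)}$. This is the mechanism used by Darmon and Granville in \cite{DG}.

Scale the progression so that the $a_i$ are integers with $\gcd(a_2,d)=1$. Then $p$ divides at most one $a_i$, and at most one of the three terms of (\ref{identity}). In the three cases, $v_p(w)$ is respectively
$$
2v_p(a_2)+4v_p(d),\qquad v_p(a_0a_4)+2v_p(2a_2^2+d^2),\qquad 3v_p(a_1a_3).
$$
Hence the projective image of inertia has order at most $2$, and it is trivial if all the $v_p(a_i)$ are even. This happens when $p\nmid m$, and then a twist of $W$ is unramified.

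If $p\mid m$, wild inertia acts by scalars. Since $p$ is odd, a twist makes $\det W$ tame, and then $W$ is tame. So the conductor exponent is at most $2$.

Finally, suppose that $P\in C_D(\bQ)$ and $p\mid D$. By \cite[\S4]{GX}, we have $D>0$ and $p\equiv1\pmod{24}$. The prime $p$ divides $a_3$, so $e=6$ and $\varphi$ commutes with $\gamma$. An element of order $6$ in $S_5$ generates its own centralizer, so $\bar\rho_5(G_{\bQ_p})$ is cyclic. Therefore $W=\chi_1\oplus\chi_2$, and after our twist its conductor exponent is at most $1$.
\end{pf}

\subsection{The height of a modular abelian variety}

The next lemma adapts the argument with congruences of Murty and Pasten \cite{MP} from elliptic curves to arbitrary newforms.

\begin{lem}\label{Af}
If $f$ is a newform of weight $2$ on $\Gamma_1(N)$ and $g=\dim A_f$, then $h_F(A_f)\ll gN\log^2N$.
\end{lem}

\begin{pf}
Let $J$ be the Jacobian of the model of $X_1(N)$ over $\bQ$ in which the cusp $\infty$ is rational. We take for $A_f$ the quotient $J/J'$, with $J'$ connected, whose differentials are spanned by the conjugates $f^\sigma$. Let $A_f^\vee\subset J$ be the dual variety, and let $\delta=\#(A_f^\vee\cap J')$ be the degree of $A_f^\vee\to A_f$.

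We first bound $\delta$. Let $\varepsilon$ be the character of $f$, and put $s=\dim S_2(N,\varepsilon)\ll N\log N$. The operators $T_n$ with $\gcd(n,N)=1$ are simultaneously diagonalizable on this space. Two different systems of eigenvalues differ at some $n\le N^6$. This follows from the valence formula, applied to the forms $\sum_{\gcd(n,N)=1}a_nq^n$ on $\Gamma_1(N^3)$. So we can choose integers $0\le c_n\le s^2$ such that
$$
U=\sum_{n\le N^6,\ \gcd(n,N)=1}c_nT_n
$$
takes different values on different systems. Its eigenvalues and their conjugates have absolute value $N^{O(1)}$.

Let $u_f$ be the eigenvalue of $U$ on $f$. Divide the minimal polynomial of $U$ on $S_2(N,\varepsilon)$ by the minimal polynomial of $u_f$ over $\bQ(\varepsilon)$, and call the quotient $\nu$. Its coefficients lie in $\bZ[\varepsilon]$, and $\nu(u_f)\ne0$. Lift these coefficients to integral combinations of diamond operators, to get a polynomial $\tilde\nu$. Put
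$$
T=\tilde\nu(U)\sum_{a\in(\bZ/N\bZ)^*}{\rm Tr}_{\bQ(\varepsilon)/\bQ}\big(\varepsilon(a)^{-1}\big)\langle a\rangle\ \in\End(J).
$$
Then $Tf^\sigma=\sigma(\theta)f^\sigma$, where $\theta=\phi(N)\nu(u_f)$. By multiplicity one, $T$ kills the orthogonal complement of the forms $f^\sigma$. So $T$ vanishes on $J'$, and it induces on $A_f^\vee$ an isogeny of degree $\prod_\sigma|\sigma(\theta)|^2$. Hence
$$
\log\delta\ll gs\log N\ll gN\log^2N.
$$

Now let $\omega_1,\dots,\omega_g$ be a basis of the N\'eron differentials of $A_f$ over $\bZ$. Let $\Lambda$ be the lattice spanned by their pull-backs to $X_1(N)$, with the norm $\|\omega\|^2=\frac i2\int\omega\wedge\bar\omega$. The curve has a smooth model over $\bZ$ whose completion along $\infty$ has coordinate ring $\bZ[[q]]$ (see \cite[\S\S9.3, 12.3]{DI}). By the N\'eron mapping property, each $\omega\in\Lambda$ has the form $\sum_{n\ge1}e_nq^n\,dq/q$ with $e_n\in\bZ$.

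If $\omega\ne0$, then $e_n\ne0$ for some $n\le N^2$. The region $0\le{\rm Re}\,z<1$, ${\rm Im}\,z>1/N$ injects into $X_1(N)$, so
$$
\|\omega\|^2\ge\frac{\pi}{n}\exp(-4\pi n/N)\ge\exp(-O(N)).
$$
By Minkowski's theorem, the Gram determinant $\det\Lambda$ is at least $\exp(-O(gN))$.

Up to an absolute constant, our norm is dual to the Riemann form of $J$. The volume of $A_f^\vee(\bC)$ for this form is a positive integer. Therefore, with $\Omega=\omega_1\wedge\dots\wedge\omega_g$,
$$
\int_{A_f(\bC)}|\Omega\wedge\bar\Omega|=\frac1\delta\int_{A_f^\vee(\bC)}|\Omega\wedge\bar\Omega|\ \ge\ \frac{\det\Lambda}{\delta}\exp(-O(g)).
$$
The stable height is at most the Faltings height over $\bQ$, which is $-\frac12$ times the logarithm of the left hand side, up to $O(g)$. The lemma follows.
\end{pf}

\noindent{\bf Proof of Theorem \ref{height}.}
Choose $f$ as in Lemma \ref{level}, with character $\varepsilon$. The moduli problem with full level $5$ structure is fine, and its curve has bounded degree over $X^*$. So $A$ and its endomorphisms are defined over a number field of bounded degree.

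Over this field, $\rho_{f,\lambda}\cong r_{y,5}\otimes\chi$ for $\lambda$ above $5$, where $\chi^2=\varepsilon$. So $\rho_{f,\lambda}\cong r_{y,5}$ over a field $F$ of degree $O(N)$. The Frobenius traces of $r_{y,5}$ are rational, so the same isomorphism holds for all the conjugates of $f$. By Faltings' theorem, $A_f$ is isogenous over $F$ to $A^{g/2}$. Hence $A_f$ has a filtration by abelian subvarieties over $F$ whose $g/2$ successive quotients are $F$-isogenous to $A$.

R\'emond \cite{Re} proved that $h_F(A_1)+h_F(A_2/A_1)\le h_F(A_2)$ for every abelian subvariety $A_1\subset A_2$. So one of the quotients, say $A'$, satisfies
$$
h_F(A')\le2h_F(A_f)/g\ll N\log^2N.
$$
By the isogeny theorem of Masser and W\"ustholz, in the form of \cite[Th\'eor\`eme 1.4]{GR}, there is an isogeny $A'\to A$ whose degree is bounded by a fixed polynomial in $[F:\bQ]$ and $\max(1,h_F(A'))$. An isogeny changes $h_F$ by at most half the logarithm of its degree. Hence $h_F(A)\ll N\log^2N$.

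The surfaces parametrized by the Shimura curve of $\cO$ carry principal polarizations, and the resulting map to the moduli space of principally polarized surfaces is finite. It is given explicitly in \cite{BG}. So the theta height of $A$ is a Weil height for an ample divisor on a fixed projective curve covering $X^*$. By the explicit comparison of theta and Faltings heights \cite{Paz}, we get $h(t)\ll\max(1,h_F(A))$. Finally, (\ref{belyi}) has degree $6$, so $h(t)=6h(x(P))+O(1)$. The theorem now follows from Lemma \ref{level}.\hfill$\Box$

\section{Counting the fields and open problems}

Forgetting the variable $X_3$ maps every curve $C_D$ to the same genus $1$ curve $F^{(3)}$. It is isomorphic to the elliptic curve $y^2=x(x+2)(x+6)$, which has rank $1$ over $\bQ$ \cite[\S\S3, 6]{GX}. A rational point of $F^{(3)}$ determines $D$, as the square-free part of $2X_2^2-X_1^2$. As in \cite[\S8]{GX}, we write $D_n$ for the value given by the $n$-th multiple of a generator, so that $D_1=409$ and $D_2=4688329$.

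\begin{cor}\label{count}
For $X\ge2$, there are $O(\sqrt X\log X)$ square-free integers $D\le X$ such that $\bQ(\sqrt D)$ contains five squares in non-constant arithmetic progression. Moreover, $D_n\gg n^2/\log^2(2n)$. For a given $D>1$, the set $C_D(\bQ)$ can be found by testing $O(\sqrt D\log D)$ points of $F^{(3)}(\bQ)$.
\end{cor}

\begin{pf}
Only positive $D$ occur. By Theorem \ref{height}, the image in $F^{(3)}$ of a point of $C_D(\bQ)$ has canonical height $O(D\log^2(2D))$. Since the rank is $1$, the number of rational points of canonical height at most $L\ge1$ is $O(\sqrt L)$. This gives the first and the last statements. For the $n$-th multiple of a generator it gives $n^2\ll D_n\log^2(2D_n)$, which implies the second.
\end{pf}

We end with three questions that our method does not answer.

First, Theorem \ref{main} produces a rational point from an adelic point that survives all coverings. Outside the CM case, we do not prove that the two points are equal at the finite places, as Stoll's full conjecture predicts. The Shimura tower sees the isogeny class of the reduction of $P_p$, but it does not determine the point.

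Second, the coverings that we use are not abelian, or even solvable. We do not know whether abelian coverings suffice for the curves $C_D$. In particular, we do not know whether the Mordell--Weil sieve of \cite[\S6]{GX}, together with the local conditions, excludes every $D$ with $C_D(\bQ)=\emptyset$.

Third, Proposition \ref{shimura} depends on the five terms being equally spaced. For five squares in other positions of a progression there is in general no Shimura curve, and it would be interesting to know whether descent still decides their existence.

\begin{thebibliography}{99}

\bibitem{Al} L. Alp\"oge, \emph{Modularity and effective Mordell I}, arXiv:2109.07917.

\bibitem{BG} S. Baba and H. Granath, \emph{Genus 2 curves with quaternionic multiplication}, Canad. J. Math. 60 (2008).

\bibitem{BGr} G. Baldi and G. Grossi, \emph{Finite descent obstruction for Hilbert modular varieties}, Canad. Math. Bull. 64 (2021).

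\bibitem{Be} S. Beckmann, \emph{On extensions of number fields obtained by specializing branched coverings}, J. Reine Angew. Math. 419 (1991).

\bibitem{Bu} K. Buzzard, \emph{Integral models of certain Shimura curves}, Duke Math. J. 87 (1997).

\bibitem{Ca} H. Carayol, \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986).

\bibitem{DG} H. Darmon and A. Granville, \emph{On the equations $z^m=F(x,y)$ and $Ax^p+By^q=Cz^r$}, Bull. London Math. Soc. 27 (1995).

\bibitem{DI} F. Diamond and J. Im, \emph{Modular forms and modular curves}, in: Seminar on Fermat's Last Theorem, CMS Conf. Proc. 17, 1995.

\bibitem{El} N. D. Elkies, \emph{Shimura curve computations}, in: Algorithmic Number Theory (ANTS-III), Springer, 1998; arXiv:math/0005160.

\bibitem{Fa} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983); see also G. Faltings, G. W\"ustholz et al., \emph{Rational Points}, Vieweg, 1984.

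\bibitem{GR} \'E. Gaudron and G. R\'emond, \emph{Polarisations et isog\'enies}, Duke Math. J. 163 (2014).

\bibitem{GX} E. Gonz\'alez-Jim\'enez and X. Xarles, \emph{Five squares in arithmetic progression over quadratic fields}, Rev. Mat. Iberoam. 29 (2013); arXiv:0909.1663.

\bibitem{Gr} A. Granville, \emph{$ABC$ allows us to count squarefrees}, Internat. Math. Res. Notices (1998).

\bibitem{HS} D. Harari and J. Stix, \emph{Finite descent obstruction and fundamental groups}, in: The Arithmetic of Fundamental Groups (PIA 2010), Springer, 2012.

\bibitem{HV} D. Helm and J. F. Voloch, \emph{Finite descent obstruction on curves and modularity}, Bull. London Math. Soc. 43 (2011).

\bibitem{vK} R. von K\"anel, \emph{The effective Shafarevich conjecture for abelian varieties of $\GL_2$-type}, Forum Math. Sigma 9 (2021).

\bibitem{MP} M. R. Murty and H. Pasten, \emph{Modular forms and effective Diophantine approximation}, J. Number Theory 133 (2013).

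\bibitem{Pan} L. Pan, \emph{The Fontaine--Mazur conjecture in the residually reducible case}, J. Amer. Math. Soc. 35 (2022).

\bibitem{Pat} S. Patrikis, \emph{Variations on a theorem of Tate}, Mem. Amer. Math. Soc. 258 (2019).

\bibitem{PVZ} S. Patrikis, J. F. Voloch and Yu. G. Zarhin, \emph{Anabelian geometry and descent obstructions on moduli spaces}, Algebra Number Theory 10 (2016).

\bibitem{Paz} F. Pazuki, \emph{Theta height and Faltings height}, Bull. Soc. Math. France 140 (2012).

\bibitem{Py} E. Pyle, \emph{Abelian varieties over $\bQ$ with large endomorphism algebras and their simple components over $\Qb$}, in: Modular Curves and Abelian Varieties, Progr. Math. 224, 2004.

\bibitem{Re} G. R\'emond, \emph{Propri\'et\'es de la hauteur de Faltings}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 23 (2022).

\bibitem{Ri} K. Ribet, \emph{Abelian varieties over $\bQ$ and modular forms}, in: Modular Curves and Abelian Varieties, Progr. Math. 224, 2004.

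\bibitem{Sx} J. Stix, \emph{On the birational section conjecture with local conditions}, Invent. Math. 199 (2015).

\bibitem{St} M. Stoll, \emph{Finite descent obstructions and rational points on curves}, Algebra Number Theory 1 (2007).

\bibitem{Vo} J. Voight, \emph{Quaternion Algebras}, Grad. Texts in Math. 288, Springer, 2021.

\bibitem{Xa} X. Xarles, \emph{Squares in arithmetic progression over number fields}, J. Number Theory 132 (2012); arXiv:0909.1642.

\bibitem{Bq} \emph{An explicit height bound for integer B\"uchi quintuples}, preprint, arXiv:2612.33538.

\end{thebibliography}

\end{document}
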